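\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\Bor}{\operatorname{Bor}}
\newcommand{\bS}{\mathbf{\Sigma}^0}
\newcommand{\bP}{\mathbf{\Pi}^0}
\newcommand{\bD}{\mathbf{\Delta}^0}
\newcommand{\cat}{{}^\frown}

\begin{document}

\title[Liftings of bounded class]
{Liftings of bounded Borel class and the Banach spaces of Baire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Under the continuum hypothesis, Lebesgue measure has a lifting whose values are Borel sets. A.~H.~Stone asked whether the classes of these sets can be bounded by a countable ordinal. We prove in ZFC that they cannot, and that the same is true for bounded linear liftings and for Baire category. The underlying result concerns the spaces $B_\alpha$ of bounded functions of Baire class $\alpha$ on the Cantor set: if $\alpha<\beta\leq\omega_1$, then no bounded linear operator from $B_\beta$ into $B_\alpha$ fixes every continuous function. We also deduce that neither $B_\beta$ nor $\ell_\infty/c_0$ is isomorphic to a subspace of $B_\alpha$.
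\end{abstract}

\maketitle

\section{Introduction}

Von Neumann and M.~H.~Stone showed in \cite{neumannstone} that the Continuum Hypothesis (CH) yields a Borel lifting of Lebesgue measure. This is a Boolean endomorphism $\phi$ of the field of Borel subsets of $[0,1]$ which sends null sets to $\emptyset$ and for which $\phi(A)\triangle A$ is always null. Carlson, Frankiewicz and Zbierski \cite{cfz} found such a lifting in the model obtained by adding $\omega_2$ Cohen reals to a model of CH. In the other direction, Shelah \cite{shelah} proved it consistent that there is no Borel lifting, and Burke and Shelah \cite{burkeshelah} did the same for linear liftings.

The known constructions take countable unions at uncountably many successive steps. They give no bound on the Borel classes of the sets $\phi(A)$, even though every measurable set is almost equal to a $G_\delta$ set. A.~H.~Stone asked whether there can be a lifting whose values all lie in a single countable level of the Borel hierarchy (see Problem 535Z of \cite{fremlin}). Shelah's theorem leaves this possibility open in every model that has a Borel lifting, and to our knowledge it has remained undecided under CH.

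We answer Stone's question in the negative, with no assumption beyond ZFC. Let $B_\alpha(X)$ be the Banach space of bounded functions of Baire class $\alpha$ on a Polish space $X$, and let $B_{\omega_1}(X)$ be that of all bounded Borel functions. Whenever $1\leq\alpha<\beta\leq\omega_1$, we obtain the following:
\begin{enumerate}[(a)]
\item no bounded linear operator $B_\beta(2^\N)\to B_\alpha(2^\N)$ fixes every continuous function,
\item neither Lebesgue measure nor Baire category has a lifting with all values in $\bS_\alpha$,
\item no bounded linear operator $L_\infty[0,1]\to B_\alpha([0,1])$ assigns to each equivalence class one of its members,
\item no subspace of $B_\alpha([0,1])$ is isomorphic to $B_\beta([0,1])$,
\item no subspace of $B_\alpha([0,1])$ is isomorphic to $\ell_\infty/c_0$.
\end{enumerate}

Most of the work goes into (a). We prove it as a statement about finitely additive set functions (Theorem \ref{main}), which applies to an operator $W$ through the map $A\mapsto W(1_A)$. Passing to a suitable Cantor subset gives a version modulo a $\sigma$-ideal (Theorem \ref{lifting}). That version yields (b) when applied to $A\mapsto 1_{\phi(A)}$ and the ideal of null or meager sets. It yields (c) when applied to the images of the classes of the functions $1_A$. Statements (d) and (e) are derived from (a) in Theorem \ref{embedding}.

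No positivity is assumed in (c). For $2\leq\alpha<\omega_1$ the natural map $B_\alpha([0,1])\to L_\infty[0,1]$ is onto, so (c) says that the functions vanishing almost everywhere form an uncomplemented subspace of $B_\alpha([0,1])$. Under CH the corresponding subspace of $B_{\omega_1}([0,1])$ is complemented, by \cite{neumannstone}. Linearity cannot be dropped either: the upper limit of the averages of $f$ over $[x-1/n,x+1/n]\cap[0,1]$ is a representative of $f$ of class $2$, and it depends on $f$ in a monotone and Lipschitz way.

Statements (a) and (d) also belong to the study of the Baire classes as Banach spaces. Bade \cite{bade} proved that $B_\alpha([0,1])$ is uncomplemented in $B_\beta([0,1])$. A projection would fix all of $B_\alpha$, whereas in (a) only the separable space of continuous functions has to be fixed. Dashiell \cite{dashiell} showed that $B_\alpha([0,1])$ is not isomorphic to a complemented subspace of $B_{\omega_1}([0,1])$, and he distinguished the first class from the higher ones. For the isometric theory see \cite{jayne} and \cite{kiharapauly}. What (d) adds is that it excludes arbitrary isomorphic copies, complemented or not, at every level $\alpha\geq2$. We do not know whether, at these levels, $B_\beta([0,1])$ admits an injective operator into $B_\alpha([0,1])$.

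The plan of the proof comes from the work of Brech and Koszmider \cite{bk}, who showed that in the Cohen model $\ell_\infty/c_0$ contains no copy of $\ell_\infty(c_0(\omega_2))$. (Their method was later applied to the Calkin algebra in \cite{gk}.) They first make an operator act term by term on certain infinite disjoint sums. This is possible because uncountably many disjointly supported errors would add up to more than the norm of the operator. Then, following an idea of Dow, they exploit a coordinate which a given finite Cohen condition does not mention. Our Lemmas \ref{unions} and \ref{switch} are the counterparts of these two steps, with Baire category in place of a generic extension. The new point is that the first step can be iterated along a well-founded tree of any countable rank without losing the comeager sets obtained earlier.

Section 2 contains the two facts needed for this iteration. The use of an almost disjoint family there goes back to Whitley \cite{whitley}. Section 3 contains the iteration itself and the theorem on liftings. Its Lemma \ref{switch} is a variant of the rank arguments of Steel \cite{steel} and Miller \cite{miller} and of the category tests of M\'atrai \cite{matrai}, and we prove it in the form we need. Section 4 treats embeddings, using theorems of Rosenthal and Pe\l czy\'nski.

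Our reference for descriptive set theory is \cite{kechris}. Scalars are real, operators are bounded and linear, and function spaces carry the supremum norm. For $\alpha<\omega_1$, a bounded function belongs to $B_\alpha(X)$ if and only if the preimages of open sets are in $\bS_{\alpha+1}$. For $\alpha\geq1$ this is equivalent to being the pointwise limit of a bounded sequence of functions of lower classes (24.3 and 24.10 of \cite{kechris}). In particular, $1_A\in B_\alpha(X)$ if and only if $A\in\bD_{\alpha+1}$. The field of Borel subsets of $X$ is denoted by $\Bor(X)$, and a Cantor set is a homeomorphic copy of $2^\N$.

A map $\mu$ from a field of sets $\A$ into a Banach space is \emph{additive} if $\mu(A\cup B)=\mu(A)+\mu(B)$ for disjoint $A,B\in\A$. It is \emph{bounded} if $\sup_{A\in\A}\|\mu(A)\|<\infty$. We say that a set $G$ is \emph{comeager in} $Z$ if $G\cap Z$ is comeager in the topology of $Z$ itself.

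\section{Facts on additive maps and comeager sets}

\begin{lemma}\label{unions}
Let $Z$ be a nonempty Polish space, $\A$ a field of sets and $\mu:\A\to B_{\omega_1}(Z)$ a bounded additive map. Let $\F\subseteq\A$ be a countable subfield such that $\mu(F)$ vanishes on a comeager set for every $F\in\F$. Suppose that $(D_n)_{n\in\N}$ are pairwise disjoint members of $\F$ and that
$$D_\sigma=\bigcup_{n\in\sigma}D_n\in\A\quad\text{for every }\sigma\subseteq\N.$$
Then every finite $a\subseteq\N$ is contained in an infinite $\sigma\subseteq\N$ such that $\mu(F)$ vanishes on a comeager set for every $F$ in the field generated by $\F\cup\{D_\sigma\}$.
\end{lemma}

\begin{proof}
A member of that field has the form $(F\cap D_\sigma)\cup(F'\setminus D_\sigma)$ with $F,F'\in\F$, and $\mu$ maps it to
$$\mu(F\cap D_\sigma)+\mu(F')-\mu(F'\cap D_\sigma).$$
So it suffices to find an infinite $\sigma\supseteq a$ such that $\mu(F\cap D_\sigma)$ vanishes on a comeager set for every $F\in\F$.

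Take infinite sets $\sigma_\xi\supseteq a$, for $\xi<\omega_1$, any two of which have finite intersection, and suppose that none of them works. Fix a countable base of $Z$ consisting of nonempty sets. Borel sets have the Baire property, so for each $\xi$ there are $F\in\F$, an integer $k\geq1$, a sign $\delta\in\{-1,1\}$ and a basic set $U$ such that
\begin{equation}\label{error}
\delta\,\mu(F\cap D_{\sigma_\xi})>1/k\quad\text{on a comeager subset of }U.
\end{equation}
There are countably many quadruples $(F,k,\delta,U)$, so one of them serves uncountably many $\xi$. Let $M=\sup_{A\in\A}\|\mu(A)\|$ and choose distinct such indices $\xi_1,\dots,\xi_m$ with $m>kM$.

There is a finite $b\subseteq\N$ such that the sets $\sigma_{\xi_i}\setminus b$ are pairwise disjoint. The sets $A_i=F\cap D_{\sigma_{\xi_i}\setminus b}$ are then pairwise disjoint as well. Each $A_i$ is obtained from $F\cap D_{\sigma_{\xi_i}}$ by removing a subset which belongs to $\F$. Hence, by (\ref{error}), $\delta\mu(A_i)>1/k$ on a comeager subset of $U$. At a point $z\in U$ where all these $m$ inequalities hold we get
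$$\delta\,\mu(A_1\cup\dots\cup A_m)(z)>m/k>M,$$
contrary to the definition of $M$.
\end{proof}

We will apply Lemma \ref{unions} transfinitely many times, shrinking $Z$ after each application. After infinitely many steps the remaining space may be nowhere dense in the earlier ones. The next lemma allows us to keep the earlier comeager sets nevertheless.

Let $\Gamma$ be a countable set. A \emph{box} in $\N^\Gamma$ is a set $Z=\prod_{\gamma\in\Gamma}A_\gamma$, where the $A_\gamma$ are nonempty subsets of the discrete space $\N$. Every box is a Polish space. We say that $Z$ \emph{almost contains} a point $z\in\N^\Gamma$ if $z(\gamma)\in A_\gamma$ for all but finitely many $\gamma$.

\begin{lemma}\label{boxes}
If $G$ is comeager in a box $Z$, then there is $z\in Z$ such that $G$ is comeager in every box $Z'\subseteq Z$ which almost contains $z$.
\end{lemma}

\begin{proof}
We may assume that $G$ is a dense $G_\delta$ subset of $Z$. Consider the homeomorphisms of $Z$ which transpose two values in one coordinate. They generate a countable group $H$. Pick $z\in\bigcap_{h\in H}h^{-1}(G)$. Then $G$ contains every point of $Z$ which differs from $z$ in finitely many coordinates. If a box $Z'\subseteq Z$ almost contains $z$, then its points of this kind are dense in it. So $G\cap Z'$ is a dense $G_\delta$ subset of $Z'$.
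\end{proof}

\section{Category argument}

For each ordinal $0<\xi<\omega_1$ fix a nondecreasing sequence of ordinals $\xi[n]<\xi$ with $\sup_n(\xi[n]+1)=\xi$. Thus, if $\eta<\xi$, then $\xi[n]\geq\eta$ for all large $n$.

Given $1\leq\beta<\omega_1$, define a tree $\Tr$ of finite sequences of natural numbers, with a rank function $r$, as follows. The root $\emptyset$ has rank $\beta$. If $s\in\Tr$ and $r(s)>0$, then $s\cat n\in\Tr$ and $r(s\cat n)=r(s)[n]$ for every $n\in\N$. Nodes of rank $0$ have no successors. Put
$$L=\{s\in\Tr:r(s)=0\},\qquad I=\Tr\setminus L.$$
The tree is well-founded and $L$ is countably infinite. For $s\in\Tr$, let $\Tr_s$, $L_s$ and $I_s$ consist of those nodes of $\Tr$, $L$ and $I$, respectively, which extend or equal $s$.

Given $i\in\{0,1\}$ and $w\in\N^{I_s}$, define a labelling $v:\Tr_s\to\{0,1\}$ by $v(s)=i$ and, for $t\in I_s$ and $n\in\N$,
\begin{equation}\label{label}
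v(t\cat n)=1\quad\Longleftrightarrow\quad v(t)=0\ \text{ and }\ w(t)=n.
\end{equation}
So a node labelled $1$ has all its immediate successors labelled $0$, while a node of $I_s$ labelled $0$ has exactly one immediate successor labelled $1$, the one chosen by $w$. Put $\pi^i_s(w)=v|L_s$. Each value of $v$ depends on finitely many coordinates of $w$, so the maps
$$\pi^0_s,\pi^1_s:\N^{I_s}\to 2^{L_s}$$
are continuous. (For $s\in L$ their domain is a single point.)

If $s\in I$, we identify $2^{L_s}$ with $\prod_n2^{L_{s\cat n}}$ and write $w_n=w|I_{s\cat n}$. Then
\begin{equation}\label{recursion}
\pi^1_s(w)=\big(\pi^0_{s\cat n}(w_n)\big)_{n\in\N},
\end{equation}
and $\pi^0_s(w)$ is the same sequence with the term of index $n=w(s)$ replaced by $\pi^1_{s\cat n}(w_n)$.

\begin{lemma}\label{switch}
Let $\sigma_t\subseteq\N$ be infinite for each $t\in I$, and put $\Omega_s=\prod_{t\in I_s}\sigma_t$ for $s\in\Tr$. Suppose that $s\in I$ and that $A\subseteq2^{L_s}$ is a $\bP_{r(s)}$ set. If $(\pi^0_s)^{-1}(A)$ is comeager in $\Omega_s$, then so is $(\pi^1_s)^{-1}(A)$.
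\end{lemma}

\begin{proof}
We use induction on $r(s)$. If $r(s)=1$, then $\Omega_s$ is the discrete space $\sigma_s$. The hypothesis then says that the closed set $A$ contains the characteristic function of $\{s\cat n\}$ for every $n\in\sigma_s$. Since $\sigma_s$ is infinite, $A$ contains the zero function, which is the only value of $\pi^1_s$.

Let $r(s)>1$ and suppose that the conclusion fails. We have $\Omega_s=\sigma_s\times\prod_m\Omega_{s\cat m}$, and $\pi^1_s$ does not depend on the first factor. The complement of $A$ is a countable union of sets from the classes $\bP_\eta$ with $1\leq\eta<r(s)$, and one of these sets has a nonmeager preimage under $\pi^1_s$. So there are such an $\eta$, a $\bP_\eta$ set $D$ disjoint from $A$, and a nonempty open set $U=\prod_mU_m\subseteq\prod_m\Omega_{s\cat m}$, with $U_m=\Omega_{s\cat m}$ for all but finitely many $m$, such that
$$\big(\pi^0_{s\cat m}(w_m)\big)_{m\in\N}\in D\quad\text{for comeager many }(w_m)_{m\in\N}\in U.$$
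As $\sigma_s$ is infinite, we can choose $n\in\sigma_s$ with $U_n=\Omega_{s\cat n}$ and $r(s\cat n)\geq\eta$. In particular $s\cat n\in I$.

For $u=(w_m)_{m\neq n}\in\prod_{m\neq n}U_m$, let $D_u\subseteq2^{L_{s\cat n}}$ be the section of $D$ obtained by fixing the $m$-th coordinate at $\pi^0_{s\cat m}(w_m)$ for all $m\neq n$. This section belongs to $\bP_\eta\subseteq\bP_{r(s\cat n)}$. By the Kuratowski--Ulam theorem (8.41 of \cite{kechris}), for comeager many $u$ the set $(\pi^0_{s\cat n})^{-1}(D_u)$ is comeager in $\Omega_{s\cat n}$. For these $u$, the inductive hypothesis shows that $(\pi^1_{s\cat n})^{-1}(D_u)$ is comeager in $\Omega_{s\cat n}$ too.

Now use the description of $\pi^0_s$ given after (\ref{recursion}) and the converse direction of the Kuratowski--Ulam theorem. They show that the Borel set $(\pi^0_s)^{-1}(D)$ is comeager in $\{n\}\times U$, which is a nonempty open subset of $\Omega_s$. Since $D\cap A=\emptyset$, this contradicts the hypothesis on $A$.
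\end{proof}

\begin{theorem}\label{main}
Let $Y$ be a Cantor set, $1\leq\beta<\omega_1$, and let $\nu:\bD_{\beta+1}(Y)\to B_{\omega_1}(Y)$ be a bounded additive map such that $\nu(C)=1_C$ for every clopen $C\subseteq Y$. Then there is a $\bP_\beta$ set $E\subseteq Y$ such that $\nu(E)\notin B_\alpha(Y)$ for all $\alpha<\beta$.
\end{theorem}

\begin{proof}
Take the tree $\Tr$ of rank $\beta$ and identify $Y$ with $2^L$. We regard $Z_0=\{0,1\}\times\N^I$ as a box whose index set is $I$ with one extra element. For $z=(i,w)\in Z_0$, let $v_z$ be the labelling of $\Tr$ given by $v_z(\emptyset)=i$ and (\ref{label}), and put $\pi(z)=\pi^i_\emptyset(w)$. For $t\in L$ let
$$E_t=\{y\in Y:y(t)=1\}.$$
This set is clopen, and $\pi(z)\in E_t$ if and only if $v_z(t)=1$.

Enumerate $I$ without repetitions as $\{s_\xi:\xi<\theta\}$, where $\theta<\omega_1$, in such a way that $r(s_\xi)$ is nondecreasing in $\xi$. Fix also an injection $e:\theta\to\N$. By recursion on $\xi<\theta$ we will choose an infinite set $\sigma_{s_\xi}\subseteq\N$, a set $E_{s_\xi}\subseteq Y$ and a point $z_\xi\in Z_0$. When this has been done for all $\xi<\zeta$, where $\zeta\leq\theta$, we use the following notation:
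\begin{itemize}
\item $Z_\zeta$ is the box $\{z\in Z_0:z(s_\xi)\in\sigma_{s_\xi}\text{ for all }\xi<\zeta\}$,
\item $\F_\zeta$ is the countable field generated by the clopen subsets of $Y$ and the sets $E_{s_\xi}$ for $\xi<\zeta$,
\item $G_\zeta=\{z\in Z_0:\nu(F)(\pi(z))=1_F(\pi(z))\text{ for all }F\in\F_\zeta\}$.
\end{itemize}
For each $\xi<\theta$, writing $s=s_\xi$, we require that
\begin{enumerate}
\item $E_s\in\bP_{r(s)}$, and for $z\in Z_{\xi+1}$ we have $\pi(z)\in E_s$ if and only if $v_z(s)=1$,
\item $z_\xi\in Z_\xi$, and $G_{\xi+1}$ is comeager in every box $Z'\subseteq Z_\xi$ which almost contains $z_\xi$,
\item $z_\eta(s)\in\sigma_s$ whenever $\eta<\xi$ and $e(\eta)<e(\xi)$.
\end{enumerate}
By (1) we have $\F_\zeta\subseteq\bD_{\beta+1}(Y)$, so $G_\zeta$ is well defined.

\vskip 6pt
\noindent{\bf Claim:} \textit{If $\zeta\leq\theta$ and {\rm(1)--(3)} hold for all $\xi<\zeta$, then $G_\zeta$ is comeager in $Z_\zeta$.}
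\vskip 6pt

\noindent\textit{Proof of the claim:}
The hypothesis on clopen sets gives $G_0=Z_0$. If $\zeta>0$, then $\F_\zeta=\bigcup_{\eta<\zeta}\F_{\eta+1}$, and so $G_\zeta=\bigcap_{\eta<\zeta}G_{\eta+1}$. This intersection is countable, so by (2) it is enough to check that the box $Z_\zeta\subseteq Z_\eta$ almost contains $z_\eta$ for each $\eta<\zeta$.

Since $z_\eta\in Z_\eta$, a coordinate at which $z_\eta$ falls outside the corresponding factor of $Z_\zeta$ must be some $s_\xi$ with $\eta\leq\xi<\zeta$. By (3), such a $\xi$ satisfies $e(\xi)\leq e(\eta)$. There are only finitely many of these, which proves the claim.
\vskip 6pt

Suppose that the construction has been carried out below $\xi$, and let $s=s_\xi$. Every node $s\cat n$ has smaller rank than $s$, so it either lies in $L$ or equals $s_\eta$ for some $\eta<\xi$. In both cases $E_{s\cat n}$ is already defined and belongs to $\F_\xi\cap\bD_{r(s)}$. The pairwise disjoint sets
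$$D_n=E_{s\cat n}\setminus\bigcup_{m<n}E_{s\cat m}$$
also belong to $\F_\xi\cap\bD_{r(s)}$. Hence $D_\sigma\in\bS_{r(s)}\subseteq\bD_{\beta+1}$ for all $\sigma\subseteq\N$.

By the claim, Lemma \ref{unions} applies to the space $Z_\xi$, the fields $\F_\xi\subseteq\bD_{\beta+1}(Y)$, the bounded additive map
$$\mu(A)=\big((\nu(A)-1_A)\circ\pi\big)|Z_\xi$$
and the finite set
$$a=\{z_\eta(s):\eta<\xi,\ e(\eta)<e(\xi)\}.$$
Let $\sigma_s\supseteq a$ be the infinite set it provides, and put $E_s=Y\setminus D_{\sigma_s}$. Then (3) holds, $E_s\in\bP_{r(s)}$, and $G_{\xi+1}$ is comeager in $Z_\xi$. Lemma \ref{boxes} now gives a point $z_\xi$ satisfying (2).

To finish checking (1), let $z\in Z_{\xi+1}$. By (1) at the earlier stages, or by the definition of $E_t$ for $t\in L$, and then by (\ref{label}), we have
$$\pi(z)\in E_{s\cat n}\quad\Longleftrightarrow\quad v_z(s\cat n)=1\quad\Longleftrightarrow\quad v_z(s)=0\ \text{ and }\ z(s)=n.$$
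At most one $n$ satisfies these conditions, so they are also equivalent to $\pi(z)\in D_n$. Since $z(s)\in\sigma_s$, we conclude that $\pi(z)\in D_{\sigma_s}$ if and only if $v_z(s)=0$. This gives (1) and completes the recursion.

Let $E=E_\emptyset$, which is a $\bP_\beta$ set. In the notation of Lemma \ref{switch} we have $Z_\theta=\{0,1\}\times\Omega_\emptyset$. By the claim for $\zeta=\theta$ and by (1) for the root, for each $i\in\{0,1\}$ and comeager many $w\in\Omega_\emptyset$,
$$\nu(E)(\pi^i_\emptyset(w))=1_E(\pi^i_\emptyset(w))=i.$$
Consider $A=\{y\in Y:\nu(E)(y)\leq1/2\}$. Its preimage under $\pi^0_\emptyset$ is comeager in $\Omega_\emptyset$, while its preimage under $\pi^1_\emptyset$ is meager there. By Lemma \ref{switch}, $A\notin\bP_\beta$. But $\nu(E)\in B_\alpha(Y)$ with $\alpha<\beta$ would give $A\in\bP_{\alpha+1}\subseteq\bP_\beta$.
\end{proof}

We can now answer Stone's question. The next theorem covers the null sets of any nonatomic Borel probability measure on a Polish space, and the meager sets of any nonempty Polish space without isolated points.

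\begin{theorem}\label{lifting}
Let $X$ be a Polish space, let $\J$ be a $\sigma$-ideal of $\Bor(X)$ no member of which has countable complement, and let $1\leq\alpha<\omega_1$. There is no bounded additive map $\rho:\Bor(X)\to B_\alpha(X)$ such that
$$\{x\in X:\rho(A)(x)\neq1_A(x)\}\in\J\quad\text{for every }A\in\Bor(X).$$
In particular, there is no lifting for $\J$ with all values in $\bS_\alpha$.
\end{theorem}

\begin{proof}
Suppose that $\rho$ is such a map, and fix a Borel injection $h:X\to2^\N$. Let $X_0$ be the set of all $x\in X$ such that
$$\rho(h^{-1}(C))(x)=1_C(h(x))\quad\text{for every clopen }C\subseteq2^\N.$$
There are countably many clopen sets, so $X_0$ is Borel and $X\setminus X_0\in\J$. Hence $X_0$ is uncountable. The map $h$ is continuous for some finer Polish topology on $X$, and $X_0$ contains a Cantor set $P$ for that topology (13.11 and 13.6 of \cite{kechris}). By compactness the two topologies agree on $P$. So $h|P$ is a homeomorphism onto a Cantor set $Y\subseteq2^\N$.

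Let $g:2^\N\to Y$ be a continuous retraction (2.8 of \cite{kechris}). For Borel $A\subseteq Y$ put
$$\nu(A)=\rho\big(h^{-1}(g^{-1}(A))\big)\circ(h|P)^{-1}.$$
This is a bounded additive map into $B_\alpha(Y)$. If $A$ is clopen in $Y$, then $g^{-1}(A)$ is clopen in $2^\N$, and since $P\subseteq X_0$ we get $\nu(A)(y)=1_A(g(y))=1_A(y)$ for all $y\in Y$. This contradicts Theorem \ref{main} with $\beta=\alpha+1$.

If $\phi$ were a lifting for $\J$ with values in $\bS_\alpha\subseteq\bD_{\alpha+1}$, then $\rho(A)=1_{\phi(A)}$ would be a map of the kind just excluded.
\end{proof}

The assumption on $\J$ cannot be weakened. If $C$ is countable and $X\setminus C\in\J$, then $\rho(A)=1_{A\cap C}$ is such a map with values in $B_2(X)$.

\section{Isomorphic embeddings into $B_\alpha(X)$}

We use the following two classical results.
\begin{itemize}
\item (Rosenthal \cite{rosenthal}) Let $K$ be compact and metrizable, and let $R$ be an operator from $C(K)$ into a Banach space. If $R^*$ has nonseparable range, then $R$ is an isomorphism on some subspace isomorphic to $C(2^\N)$.
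\item (Pe\l czy\'nski \cite{pelczynski}) In a separable Banach space, every subspace isomorphic to $C(2^\N)$ contains a subspace which is isomorphic to $C(2^\N)$ and complemented in the whole space.
\end{itemize}

We also need to extend operators from continuous functions to Borel functions. Let $K_1,K_2$ be compact metrizable spaces and $U:C(K_1)\to C(K_2)$ an operator. For bounded Borel $f$ put
$$\widetilde U(f)(y)=\int_{K_1}f\,d(U^*\delta_y),\qquad y\in K_2.$$
This extends $U$ without increasing its norm. By dominated convergence and induction on $\gamma<\omega_1$, the operator $\widetilde U$ maps $B_\gamma(K_1)$ into $B_\gamma(K_2)$.

\begin{lemma}\label{control}
Let $K$ be a Cantor set, $X$ a Polish space, $\alpha<\omega_1$, and let $T:B_{\alpha+1}(K)\to B_\alpha(X)$ be an operator. For $x\in X$, let $\mu_x$ be the signed Radon measure on $K$ such that
$$T(f)(x)=\int_Kf\,d\mu_x\quad\text{for all }f\in C(K).$$
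Then $\{\mu_x:x\in X\}$ is separable in norm. Consequently there is a finite positive Borel measure $\lambda$ on $K$ with respect to which every $\mu_x$ is absolutely continuous.
\end{lemma}

\begin{proof}
Suppose that this set is not separable. Then there are $\varepsilon>0$ and an uncountable $S\subseteq X$ such that all pairs of distinct points of $S$ lie in
$$O=\{(x,x')\in X^2:\|\mu_x-\mu_{x'}\|>\varepsilon\}.$$
Since $C(K)$ is separable, there is a finer Polish topology $\tau$ on $X$ for which $T(f)$ is continuous for every $f\in C(K)$. The set $O$ is open for $\tau\times\tau$. After removing countably many points, we may assume that $S$ has no $\tau$-isolated points.

Fix a complete metric for $\tau$. By recursion on finite binary sequences $u$, choose $\tau$-open sets $H_u$ meeting $S$, of diameter at most $2^{-|u|}$, such that the $\tau$-closures of $H_{u\cat0}$ and $H_{u\cat1}$ lie in $H_u$ and $H_{u\cat0}\times H_{u\cat1}\subseteq O$. At each step it suffices to take small neighbourhoods of two distinct points of $S\cap H_u$. This scheme defines a Cantor set $P$ such that $(x,x')\in O$ for all distinct $x,x'\in P$. By compactness, $\tau$ agrees on $P$ with the original topology.

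Define $R:C(K)\to C(P)$ by $R(f)=T(f)|P$. Since $R^*\delta_x=\mu_x$ for $x\in P$, the range of $R^*$ is nonseparable. By Rosenthal's theorem, $R$ is an isomorphism on a subspace $M$ isomorphic to $C(2^\N)$. By Pe\l czy\'nski's theorem, there are an isomorphism $j$ of $C(2^\N)$ onto a subspace of $R(M)$ and a projection $Q$ of $C(P)$ onto that subspace. Put
$$U=(R|M)^{-1}j:C(2^\N)\to C(K),\qquad V=j^{-1}Q:C(P)\to C(2^\N).$$
Then $VRU$ is the identity of $C(2^\N)$. Therefore
$$W(f)=\widetilde V\big(T(\widetilde U(f))|P\big)$$
defines an operator $W:B_{\alpha+1}(2^\N)\to B_\alpha(2^\N)$ which fixes every continuous function. The map $A\mapsto W(1_A)$ contradicts Theorem \ref{main}.

For the last assertion, take a sequence $(\mu_{x_n})_{n\in\N}$ which is norm dense in $\{\mu_x:x\in X\}$ and put $\lambda=\sum_n2^{-n}|\mu_{x_n}|$.
\end{proof}

\begin{theorem}\label{embedding}
Let $X$ and $Y$ be Polish spaces, with $Y$ uncountable, and let $\alpha<\beta\leq\omega_1$. Then neither $B_\beta(Y)$ nor $\ell_\infty/c_0$ is isomorphic to a subspace of $B_\alpha(X)$.
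\end{theorem}

\begin{proof}
Let $T:B_\beta(Y)\to B_\alpha(X)$ be an operator. For any Cantor set $K\subseteq Y$, extension by zero identifies $B_{\alpha+1}(K)$ with a subspace of $B_\beta(Y)$. We choose Cantor sets $K_1\supseteq K_2\supseteq\dots$ in $Y$, starting with an arbitrary one. Given $K_i$, apply Lemma \ref{control} to $T|B_{\alpha+1}(K_i)$ to obtain measures $\mu^i_x$ and $\lambda_i$ on $K_i$. Since $K_i$ contains uncountably many pairwise disjoint Cantor sets, one of them is $\lambda_i$-null, and we take it as $K_{i+1}$.

Write $K_i\setminus K_{i+1}$ as the union of an increasing sequence $(C_{i,k})_{k\in\N}$ of relatively clopen subsets of $K_i$. For every $x\in X$,
$$\lim_{k\to\infty}T(1_{C_{i,k}})(x)=\mu^i_x(K_i\setminus K_{i+1})=\mu^i_x(K_i)=T(1_{K_i})(x).$$
For fixed $k$ the sets $C_{1,k},C_{2,k},\dots$ are pairwise disjoint. So, for all $m$ and $x$,
\begin{equation}\label{small}
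\Big|T\Big(\sum_{i=1}^m1_{K_i}\Big)(x)\Big|=\lim_{k\to\infty}\Big|T\Big(\sum_{i=1}^m1_{C_{i,k}}\Big)(x)\Big|\leq\|T\|.
\end{equation}
As $\|\sum_{i=1}^m1_{K_i}\|=m$, the operator $T$ is not bounded below.

Now let $T:\ell_\infty/c_0\to B_\alpha(X)$ be an operator, and write $[f]$ for the class of $f\in\ell_\infty$. We choose infinite sets $\N=N_1\supseteq N_2\supseteq\dots$ as follows. Given $N_i$, fix an injection $q_i:N_i\to2^\N$ with dense range. Apply Lemma \ref{control} to the operator
$$B_{\alpha+1}(2^\N)\ni f\longmapsto T([f\circ q_i]),$$
where $f\circ q_i$ is extended by zero outside $N_i$, and let $\lambda_i$ be the resulting measure. Choose $t_i\in2^\N$ with $\lambda_i(\{t_i\})=0$, and then an infinite $N_{i+1}\subseteq N_i$ such that $(q_i(n))_{n\in N_{i+1}}$ converges to $t_i$.

Let $(H_{i,k})_{k\in\N}$ be an increasing sequence of clopen sets with union $2^\N\setminus\{t_i\}$. The set $C_{i,k}=q_i^{-1}(H_{i,k})\setminus N_{i+1}$ differs from $q_i^{-1}(H_{i,k})$ by a finite set. Since $\lambda_i(\{t_i\})=0$, it follows as before that
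$$\lim_{k\to\infty}T([1_{C_{i,k}}])(x)=T([1_{N_i}])(x)\quad\text{for every }x\in X.$$
For fixed $k$ the sets $C_{i,k}\subseteq N_i\setminus N_{i+1}$ are pairwise disjoint, so the computation in (\ref{small}) gives
$$\Big\|T\Big(\sum_{i=1}^m[1_{N_i}]\Big)\Big\|\leq\|T\|.$$
But $\|\sum_{i=1}^m[1_{N_i}]\|=m$, because $N_m$ is infinite. Hence $T$ is not bounded below.
\end{proof}

\end{document}
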